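# Pseudo-locality along Ricci flow without completeness: the optimal rate and the optimal entropy threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the entropy version of the pseudo-locality theorem for Ricci flows that need not be complete, assuming only that the relevant balls stay relatively compact. If the initial local entropy at each scale $t$, on the ball of radius $A\sqrt t$, is at least $-\delta$, then $t|Rm|\le C\sqrt\delta+e^{-(A-C)^2/8}$ at the center. The square root and the constant $1/8$ are optimal. The estimate holds for every $\delta$ below the entropy gap of ancient solutions and fails above it. The main tool is an entropy formula with a confining potential.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Almost monotonicity on incomplete flows. 4. Regularity and gap theorems. 5. The pseudo-locality theorem. 6. Optimality. 7. Further questions.

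## 1. Introduction

Perelman's pseudo-locality theorem [Pe] controls the curvature of a closed Ricci flow near a region that is initially almost Euclidean. Chau-Tam-Yu [CTY] extended it to complete flows with bounded curvature. B. Wang [WB] expressed the hypothesis through the local entropy $\boldsymbol\mu$, which unified Perelman's version with that of Tian-Wang [TW]. Huang-Peng [HP1, HP2] recently removed the curvature assumption on the flow. The strongest form known to us is the following.

**Theorem 1.1 (Wang [WB, Theorem 1.2]; Huang-Peng [HP2, Theorem 1.1]).** *Given $\alpha\in(0,\frac1{100m})$, there is $\delta=\delta(\alpha,m)>0$ such that, on any complete Ricci flow $\{(M^m,g(t)),0\le t\le T\}$ with*
$$\inf_{0<t\le T}\boldsymbol\mu\big(B_{g(0)}(x_0,\delta^{-1}\sqrt t),g(0),t\big)\ge-\delta^2,$$
*one has $t|Rm|\le\alpha$ and $\mathrm{inj}\ge\alpha^{-1}\sqrt t$ on $B_{g(t)}(x_0,\alpha^{-1}\sqrt t)$. Balls centered there with radius below $\alpha^{-1}\sqrt t$ have volume ratio at least $(1-\alpha)\omega_m$.*

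This theorem still needs a global hypothesis, completeness. Its constant comes from a compactness argument, so it gives no rate. It also does not say how much entropy may be lost before the curvature bound fails. We address all three points.

Define the *entropy gap*
$$\delta_*(m):=\inf\big\{\delta:\ \text{some non-flat ancient flow has }\boldsymbol\nu(M^m,g(t))\ge-\delta\text{ for all }t\le0\big\},\tag{1.1}$$
where the ancient flows are complete with bounded curvature. Applying Theorem 1.1 on longer and longer time intervals shows that $\delta_*>0$. The shrinking sphere shows that $\delta_*\le-\boldsymbol\nu(\mathbb S^m)\le1-\log2$.

**Theorem 1.2 (Pseudo-locality with optimal rate and threshold).** *For each $m\ge2$ and $0<\delta_1<\delta_*(m)$ there is $C=C(m,\delta_1)$ with the following property.*

*Suppose $\{(M^m,g(t)),0\le t\le T\}$ is a smooth Ricci flow, not necessarily complete. Suppose that for some $A>0$ and $\delta\in[0,\delta_1]$,*
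$$B_{g(t)}(x_0,A\sqrt T)\Subset M\quad\text{for all }t\in[0,T],\tag{1.2}$$
$$\inf_{0<t\le T}\boldsymbol\mu\big(B_{g(0)}(x_0,A\sqrt t),g(0),t\big)\ge-\delta.\tag{1.3}$$
*Then at every $(x,t)$ with $t>0$ and $a:=A-2t^{-1/2}d_{g(t)}(x,x_0)\ge C$, we have*
$$t|Rm|(x,t)\le C\sqrt\delta+e^{-(a-C)^2/8},\tag{1.4}$$
$$t^{-1/2}\,\mathrm{inj}(x,t)\ge C^{-1}\min\big\{a,\sqrt{\log(1/\delta)}\big\}.\tag{1.5}$$

Theorem 1.2 contains Theorem 1.1. Indeed, (1.2) holds on complete flows, and the volume estimate follows from (1.4), (1.5) and Günther's comparison theorem. To get $t|Rm|(x_0,t)\le\alpha$, it now suffices to have $\delta\le c\alpha^2$ and $A\ge\sqrt{8\log(1/\alpha)}+C$.

Condition (1.2) cannot be dropped. Topping's example (see [C1, §1]) consists of incomplete flows that start from a fixed flat square and become singular in arbitrarily short time. On incomplete manifolds, L. Cheng [C1] constructed *one* flow satisfying pseudo-locality, whereas Theorem 1.2 applies to *every* flow satisfying (1.2). Local estimates under a hypothesis like (1.2) were obtained in low dimensions by B.-L. Chen [Ch].

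**Theorem 1.3 (Optimality).** *There are $c,A_0>0$, depending on $m$, such that the following hold.*

*(a) If $A\ge A_0$ and $0\le\delta\le cA^{-4}$, then some shrinking round sphere satisfies (1.2) and (1.3) with $T=1$, and has*
$$|Rm|(x_0,1)\ge c\big(\sqrt\delta+A^{-1}e^{-A^2/8}\big).$$

*(b) If $\delta>\delta_*(m)$, then (1.2) and (1.3) give no bound on $T|Rm|(x_0,T)$, however large $A$ is.*

*(c) $\delta_*(2)=1-\log2$ and $\delta_*(3)=\frac32-\log(2\sqrt\pi)$.*

For $m\ge4$ the threshold is sharp, but we do not determine its numerical value; see Section 7. We make no optimality claim for (1.5) or for the factor $2$ in the definition of $a$.

Perelman's theorem takes the following form, where $\mathbf I$ denotes the isoperimetric constant.

**Corollary 1.4 (Local and quantitative version of Perelman's theorem).** *There are $\epsilon,C>0$, depending on $m$, with the following property. Let $T\le\epsilon r^2$ and $0\le\delta\le\epsilon$, and suppose $B_{g(t)}(x_0,r)\Subset M$ for all $t\in[0,T]$. If $B_{g(0)}(x_0,r)$ satisfies $R\ge-r^{-2}$ and $\mathbf I\ge(1-\delta)\mathbf I(\mathbb R^m)$, then*
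$$t|Rm|\le C\sqrt{\delta+t/r^2}\quad\text{on }B_{g(t)}(x_0,r/4).$$

*Outline proof of Theorem 1.2.* The monotonicity arguments of [WA, CMZ, HP2] use the conjugate heat equation on all of $M$. We instead add a potential $V$ that becomes very large near the boundary of a compact space-time region. Potentials in Harnack estimates go back to Li-Yau [LY], and testing against a forward heat solution goes back to [Pe, §9].

If $V$ is also added to the scalar curvature in Perelman's Harnack quantity, the only errors are $\square V$ and $V$. Perelman's distance estimate controls $\square V$ from the correct side, and the absorption caused by $V$ pays for both errors. This gives almost monotonicity with a Gaussian error, together with an $L^2$ bound on the soliton tensor $S$ (Theorem 3.1).

Differentiating $S$ twice recovers the full curvature tensor, which gives an estimate linear in $\|S\|_{L^2}$ (Proposition 4.1). This step replaces the compactness arguments in the $\epsilon$-regularity theorems of [HN, Ba, WB]. The square root is suggested by Cheng's expansion of the entropy [C2], whose leading term is quadratic in $Rm$. The point selection and the continuity argument are adapted from [Pe, §10] and [WB, §4]. ∎

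**List of notations.**

- $B_t(x,r)=B_{g(t)}(x,r)$, $\ d_t(x)=d_{g(t)}(x,x_0)$, $\ dv_t=dv_{g(t)}$.
- $\square=\partial_t-\Delta$ and $\square^*=-\partial_t-\Delta+R$.
- For $u=(4\pi\tau)^{-m/2}e^{-f}$, the soliton tensor is $S=Rc+\nabla^2f-\frac{g}{2\tau}$.

Section 2 collects elementary facts. Sections 3 and 4 contain the two analytic ingredients. Theorem 1.2 and Corollary 1.4 are proved in Section 5, and Theorem 1.3 in Section 6.

## 2. Preliminaries

Put
$$P_\tau(\varphi):=\tau(-4\varphi\Delta\varphi+R\varphi^2)-\varphi^2\log\varphi^2-\Big(m+\frac m2\log4\pi\tau\Big)\varphi^2.$$
For compactly supported $\varphi$ let $\mathcal W(g,\varphi,\tau)=\int P_\tau(\varphi)\,dv$. After integrating by parts, this is defined for Lipschitz $\varphi$. The local entropy $\boldsymbol\mu(\Omega,g,\tau)$ is the infimum of $\mathcal W$ over $\varphi$ compactly supported in $\Omega$ with $\int\varphi^2=1$, and $\boldsymbol\nu(M,g)=\inf_{\tau>0}\boldsymbol\mu(M,g,\tau)$. The local entropy is invariant under parabolic rescaling and does not decrease when $\Omega$ shrinks.

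If $\eta\varphi$ has compact support, integration by parts gives
$$\int\eta^2P_\tau(\varphi)=\mathcal W(g,\eta\varphi,\tau)-\int\big(4\tau|\nabla\eta|^2-\eta^2\log\eta^2\big)\varphi^2.\tag{2.1}$$
If $\varphi$ is supported in $\Omega$ and $Z=\int\varphi^2$, then
$$\mathcal W(g,\varphi,\tau)\ge Z\,\boldsymbol\mu(\Omega,g,\tau)-Z\log Z.\tag{2.2}$$

**Lemma 2.1 (Non-collapsing).** *Suppose $B=B_0(y,1)\Subset M$, $|Rm|\le1$ on $B\times[-1,0]$, and $\boldsymbol\mu(B,g(-1),1)\ge-1$. Then $\mathrm{inj}(y,0)\ge\iota$, where $\iota=\iota(m)\in(0,1)$.*

*Proof.* The metrics $g(t)$ are uniformly equivalent on $B$. Test with the normalization of $(\frac12-d_{g(0)}(y,\cdot))_+$. The Bishop-Gromov and Jensen inequalities give $-1\le C(m)+\log|B_0(y,\frac12)|$. Now apply [CGT]. ∎

We use Perelman's distance estimates [Pe, Lemma 8.3]. If $Rc\le(m-1)k$ on $B_t(x_0,r)$, then outside this ball
$$\square d_t\ge-(m-1)\big(\tfrac23kr+r^{-1}\big).\tag{2.3}$$
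If the same bound also holds on $B_t(x,r)$, then $\frac d{dt}d_t(x)\ge-2(m-1)(\frac23kr+r^{-1})$.

Both estimates are local. If $B_t(x_0,A)\Subset M$ for all $t$ in a compact interval and $D<A$, then $\{(x,t):d_t(x)\le D\}$ is compact and $\min\{d_t,D\}$ is Lipschitz. This is because nearby time slices are uniformly close on compact sets. Since $d_t$ is locally semiconcave away from $x_0$, (2.3) also holds in the sense of distributions. Integrating the second estimate backward in time gives the next lemma.

**Lemma 2.2 (Confinement of world-lines).** *Suppose $|Rm|\le4r^{-2}$ on the compact set $\{s'\le t\le s,\ d_t\le D+r\}$. If $d_s(x)+8m(s-s')/r\le D$, then $d_t(x)\le D$ for all $t\in[s',s]$.*

A *barrier* on a flow over $[0,s]$ is a locally Lipschitz function $\rho$ on $M\times[0,s]$ such that $\{\rho\le1\}$ is compact and
$$|\nabla\rho|\le1,\qquad\square\rho\ge0\quad\text{weakly on }\{\rho<1\}.$$
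We write $\Omega_t(r)=\{\rho(\cdot,t)<r\}$.

**Lemma 2.3 (Existence of barriers).** *Let $s\le1$, $A\ge4$, $K\ge1$ and $L=8+4m\sqrt K$. Suppose that for $0\le t\le s$ we have $B_t(x_0,A)\Subset M$ and $t|Rm|\le K$ on $B_t(x_0,\sqrt t)$. Then there is a barrier with*
$$\{\rho\le1\}\subset\{d_t\le A-1\},\qquad\rho<d_t-A+L-2.$$

*Proof.* By smoothness, there is $t_*\in(0,1)$ such that $|Rm|\le K/t_*$ on $B_t(x_0,\sqrt{t_*/K})$ for $t\le t_*$. Then (2.3) gives $\square d_t\ge-2m\sqrt K\max\{t,t_*\}^{-1/2}$ where $d_t>1$.

Choose a smooth convex $\omega$ with $\omega=2$ on $[0,1]$, $\omega(r)=r$ for $r\ge3$, and $\omega''\le1$. Then $r\le\omega(r)\le r+2$, and
$$\rho=\omega\big(\min\{d_t,A-\tfrac12\}\big)+2m\sqrt K\int_0^t\max\{t',t_*\}^{-1/2}dt'+t-(A-2)$$
has the required properties. ∎

## 3. Almost monotonicity on incomplete flows

**Theorem 3.1 (Entropy formula inside a barrier).** *There is a numerical constant $C_0$ with the following property. Let $\rho$ be a barrier on a Ricci flow over $[0,s]$. Let $\tau(t)=\tau_s+s-t$, where $\tau_s>0$ and $\tau(0)\le1$. Let $a\ge2$, and let $\phi\in C_c^\infty(\Omega_s(-a))$ satisfy $\int\phi^2dv_s=1$.*

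*Then there is a smooth positive solution of $\square^*u=0$ on $\{\rho<0\}$ such that $u(\cdot,s)\ge\phi^2$, $\ \int_{\Omega_t(0)}u\,dv_t\le2$ for all $t$, and*
$$\int_0^s\!\!\int_{\Omega_t(-2)}\tau|S|^2u\,dv_t\,dt\le\mathcal W(g(s),\phi,\tau_s)-\boldsymbol\mu(\Omega_0(1),g(0),\tau(0))+C_0e^{-a^2/4}.\tag{3.1}$$
*In particular,*
$$\boldsymbol\mu(\Omega_s(-a),g(s),\tau_s)\ge\boldsymbol\mu(\Omega_0(1),g(0),\tau_s+s)-C_0e^{-a^2/4}.\tag{3.2}$$

*Proof.* We use a large parameter $k$. The letter $C$ denotes numerical constants, and $o(1)$ refers to $k\to\infty$ with all other data fixed.

*Step 1. The potential.*

Fix a smooth nondecreasing $\Psi$ on $(-\infty,1)$ with $\Psi=0$ on $(-\infty,0]$ and $\Psi(r)=24(1-r)^{-2}$ for $r\ge\frac12$. Then $\Psi''\le\frac14\Psi^2+C$.

Let $\theta_k$ be smooth, concave and nondecreasing, with $\theta_k(y)=y$ for $y\le k-1$ and $\theta_k(y)=k$ for $y\ge k+1$. Put $\Psi_k=\theta_k\circ\Psi$, extended by $k$ to $[1,\infty)$. Wherever $\theta_k'(\Psi)\ne0$ we have $\Psi\le\Psi_k+2$. Hence $\Psi_k''\le\frac12\Psi_k^2+C$.

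Set $V=\Psi_k(\rho)$. Then $V=0$ on $\{\rho\le0\}$, $V=k$ on $\{\rho\ge1\}$, and weakly
$$\square V=\Psi_k'\,\square\rho-\Psi_k''|\nabla\rho|^2\ge-\tfrac12V^2-C\,\mathbf 1_{\{\rho>0\}}.\tag{3.3}$$

For $b>0$ let $E_b=\exp\big(\frac b2\min\{\rho,0\}+\frac{b^2}4t\big)$. Then
$$\square E_b\ge0,\qquad E_b\ge1\ \text{ on }\{\rho\ge0\},\qquad E_b\le e^{-b^2/4}\ \text{ on }\{\rho\le-b\}.\tag{3.4}$$

*Step 2. Two heat flows with absorption.*

Choose open sets $U'\Subset U\Subset M$ with $\{\rho\le1\}\subset U'\times[0,s]$ and $\partial U$ smooth or empty. Choose $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{U'}$. Choose $\eta\in C_c^\infty(\Omega_0(1))$ with $0\le\eta\le1$, $|\nabla\eta|\le2$, and $\eta=1$ where $\rho(\cdot,0)\le0$. On $U\times[0,s]$ solve
$$(\square+V)h=0,\qquad h(\cdot,0)=\eta^2,\qquad h|_{\partial U}=0.$$
Then $0\le h\le1$. By (3.4), $1-E_2$ is a weak subsolution lying below $h$ on the parabolic boundary. Therefore
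$$h\ge1-e^{-1}>\tfrac12\quad\text{on }\{\rho\le-2\}.\tag{3.5}$$

Let $\varphi=\phi/\sqrt{h(\cdot,s)}$. Then $\int\varphi^2dv_s<1.6$. Since $V=0$ near $\operatorname{supp}\phi\times\{s\}$, interior estimates bound $\varphi$ in $C^2$ independently of $k$. Now solve backward in time
$$(\square^*+V)u=0,\qquad u(\cdot,s)=\varphi^2+e^{-k},\qquad u|_{\partial U}=e^{-k}.$$
The solution is positive and bounded independently of $k$. Because $V$ is Lipschitz, $u$ and $h$ are $C^{2+\alpha,1+\alpha/2}$ on $\operatorname{supp}\chi\times[0,s]$.

We claim that the terms involving derivatives of $\chi$ will be negligible. Take a smooth $\xi\ge0$ on $\overline U$ that vanishes on $\overline{U'}$ and is positive near $\operatorname{supp}\nabla\chi$. On $U\setminus\overline{U'}$ we have $V=k$. So for a small fixed $c>0$ and large $k$, the function $e^{-c\sqrt k\xi}$ is a supersolution of $\square^*+V$ there. A fixed multiple of it dominates $u$ on the parabolic boundary.

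Hence $u=O(e^{-c'\sqrt k})$ near $\operatorname{supp}\nabla\chi$. Schauder estimates at scale $k^{-1/2}$ lose only powers of $k$. Also, a positive function satisfies $|\nabla u|^2/u\le\mathrm{const}\cdot\|u\|_{C^2}$ on interior subsets. Thus, on $\operatorname{supp}\nabla\chi\times[0,s]$,
$$u+|\nabla^2u|+\frac{|\nabla u|^2}{u}+|u\log u|=O(e^{-c''\sqrt k}),\qquad|\nabla h|\text{ grows at most polynomially in }k.\tag{3.6}$$

*Step 3. Little mass reaches the potential.*

For $\psi\in\{1,E_a,V,h\}$, (3.6) gives, in the weak sense,
$$\frac d{dt}\int\chi\psi u\,dv_t=\int\chi u\,(\square+V)\psi\,dv_t+o(1).$$
Taking $\psi=1$ and $\psi=E_a$, we find for large $k$ and all $t$ that
$$\int\chi u\,dv_t\le2,\qquad\int_{\{\rho\ge0\}}\chi u\,dv_t\le2e^{-a^2/4}.\tag{3.7}$$
Next take $\psi=V$. By (3.3), $(\square+V)V\ge\frac12V^2-C\mathbf 1_{\{\rho>0\}}$. Moreover $\int\chi Vu\,dv_s=o(1)$, since $V(\cdot,s)=0$ on $\operatorname{supp}\varphi$. Hence
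$$\int_0^s\!\!\int\chi V^2u\,dv_t\,dt\le Ce^{-a^2/4}+o(1).\tag{3.8}$$
Finally, $\psi=h$ gives
$$Z:=\int\eta^2u\,dv_0=\int h\varphi^2dv_s+o(1)=1+o(1).\tag{3.9}$$

*Step 4. The entropy formula.*

Write $u=(4\pi\tau)^{-m/2}e^{-f}$ and define
$$w=\tau\big(2\Delta f-|\nabla f|^2+R+V\big)+f-m,\qquad\text{so that}\quad wu=P_\tau(\sqrt u)+\tau Vu.$$
Suppose first that $V$ is smooth. The operator $\mathcal L=-\partial_t-\Delta+2\nabla f\cdot\nabla$ satisfies $(\square^*+V)(\psi u)=u\mathcal L\psi$, and
$$-\partial_tf=\Delta f-|\nabla f|^2+R-\frac m{2\tau}+V.$$
When $V=0$, Perelman's identity [Pe, Proposition 9.1] reads $\mathcal Lw=-2\tau|S|^2$. The extra term $V$ in $-\partial_tf$ contributes the linearization of $w-\tau V$ with respect to $f$ in the direction $V$. Thus
$$\mathcal L(w-\tau V)=-2\tau|S|^2+2\tau(\Delta V-\nabla f\cdot\nabla V)+V,$$
$$\mathcal L(\tau V)=V-\tau(\partial_tV+\Delta V)+2\tau\nabla f\cdot\nabla V.$$
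Adding these cancels the terms containing $\nabla f\cdot\nabla V$:
$$\mathcal Lw=-2\tau|S|^2-\tau\,\square V+2V.$$
Since $(\square+V)h=0$, it follows that
$$\Big[\int\chi hwu\,dv_t\Big]_0^s=\iint\chi hu\big(2\tau|S|^2+\tau\square V-2V\big)-\iint wu\big(h\Delta\chi+2\nabla\chi\cdot\nabla h\big).\tag{3.10}$$

For our Lipschitz $V$, read the $\square V$ term as $\iint\tau\big(\chi hu\,\partial_tV+\nabla(\chi hu)\cdot\nabla V\big)$. Approximate $V$ by smooth functions with uniformly bounded Lipschitz constants, whose first derivatives converge almost everywhere. Keep the initial, final and boundary data fixed. The solutions converge in $C^{2,1}$ on $\operatorname{supp}\chi\times[0,s]$, so (3.10) persists.

The last integral in (3.10) is $o(1)$ by (3.6). By (3.3), (3.7), (3.8) and $0\le h,\tau\le1$,
$$\iint\chi hu(\tau\square V-2V)\ge-\iint\chi u\big(V^2+C\mathbf 1_{\{\rho>0\}}\big)\ge-Ce^{-a^2/4}-o(1).$$
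At $t=s$ we have $|\nabla u|^2/u\le4|\nabla\varphi|^2$, so $wu\le P_{\tau_s}(\varphi)+o(1)$ uniformly. Apply (2.1) with $\sqrt h$ in place of $\eta$. As $h\le1$, this gives
$$\int\chi hwu\,dv_s\le\mathcal W(g(s),\phi,\tau_s)+o(1).$$
At $t=0$, use $V\ge0$ together with (2.1), (2.2), (3.7) and (3.9):
$$\int\eta^2wu\,dv_0\ge\mathcal W(g(0),\eta\sqrt u,\tau(0))-17\int_{\{\rho>0\}}\chi u\,dv_0\ge\boldsymbol\mu(\Omega_0(1),g(0),\tau(0))-34e^{-a^2/4}-o(1).$$

Substitute these three bounds into (3.10), use (3.5), and fix $k$ so large that the $o(1)$ terms total at most $e^{-a^2/4}$. This proves (3.1). On $\{\rho<0\}$ we have $V=0$ and $\chi=1$, so $u$ has the other stated properties. ∎

On a complete flow with bounded curvature, letting $a\to\infty$ in (3.2) recovers the usual monotonicity of $\boldsymbol\mu$.

## 4. Regularity and gap theorems

**Proposition 4.1 (The soliton tensor controls the curvature linearly).** *Assume the hypotheses of Lemma 2.1, and suppose $|Rm|\le Q\le1$ on $B\times[-1,0]$. Let $G$ be the Dirichlet fundamental solution of $\square^*$ on $B_0(y,\iota/2)$ with pole $(y,0)$. Suppose $u>0$ solves $\square^*u=0$ on $B\times(-1,0)$ and, with $\tau=-t$,*
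$$u\ge G,\qquad\int_Bu\,dv_t\le2,\qquad\int_{-1}^0\!\int_B\tau|S|^2u\,dv_t\,dt\le\epsilon^2.$$
*Then $|Rm|(y,0)\le\frac18Q+C(m)\epsilon$.*

*Proof.* All constants depend only on $m$. By Lemma 2.1 and Shi's estimates [Sh], the flow has bounded geometry of every order on $B_0(y,\iota/2)\times[-\frac12,0]$. Regard $\square Rm=Rm*Rm$ as a linear system for $Rm$. Interior estimates give
$$|\nabla Rm|+|\nabla^2Rm|\le CQ\quad\text{on }B_0(y,\iota/4)\times[-\tfrac14,0].$$

For $\tau\le\theta_0(m)$, the standard lower bound for $G$ gives $u\ge c\tau^{-m/2}$ on $\hat B=B_{-\tau}(y,\sqrt\tau)$ at time $-\tau$. The mass bound and interior estimates give $|\nabla u|\le C\tau^{-(m+1)/2}$ there. So $|\nabla f|\le C\tau^{-1/2}$ on $\hat B$.

Let $\theta\le\theta_0$. There is $\tau\in[\theta/2,\theta]$ with $\tau^2\int_B|S|^2u\,dv_{-\tau}\le2\epsilon^2$. Work in the metric $\hat g=\tau^{-1}g(-\tau)$, for which $\hat B$ is a unit ball, and put $q=\tau Q$. On $\hat B$,
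$$\|S\|_{L^2}\le C\epsilon,\qquad|\nabla f|\le C,\qquad|Rm|\le q,\qquad|\nabla Rm|+|\nabla^2Rm|\le Cq\sqrt\tau.\tag{4.1}$$
The Ricci identity gives
$$\nabla_iS_{jk}-\nabla_jS_{ik}=\nabla_iR_{jk}-\nabla_jR_{ik}+R_{ijkp}\nabla_pf.$$
Differentiate once more and substitute $\nabla^2f=\frac12\hat g+S-Rc$:
$$\tfrac12R_{ijkl}=\nabla_l(\nabla_iS_{jk}-\nabla_jS_{ik})-\nabla_l(\nabla_iR_{jk}-\nabla_jR_{ik})-\nabla_lR_{ijkp}\nabla_pf-R_{ijkp}(S_{lp}-R_{lp}).$$

Choose a cutoff $\zeta\ge0$ on $\hat B$ with $\|\zeta\|_{C^2}\le C$ and $\int\zeta\ge c$. Multiply the identity by $\zeta R_{ijkl}$, integrate, and move both derivatives off $S$. By (4.1) and $q\le\sqrt\tau\le1$,
$$\int\zeta|Rm|^2dv_{\hat g}\le Cq\epsilon+Cq^2\sqrt\tau.$$
In the original scale, $|Rm|(\cdot,-\tau)\ge|Rm|(y,0)-CQ\sqrt\tau$ on $\hat B$. Therefore
$$|Rm|^2(y,0)\le C\theta^{-1}Q\epsilon+C\sqrt\theta\,Q^2.$$
Fix $\theta$ with $C\sqrt\theta\le\frac1{256}$ and apply Young's inequality. ∎

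**Proposition 4.2 (Gap below the threshold).** *For each $\delta_2<\delta_*(m)$ there is $F_0\ge1$ such that no Ricci flow on $[-F_0,0]$ satisfies all of the following:*

- *$B=B_0(y,F_0)\Subset M$;*
- *$|Rm|\le4$ on $B\times[-F_0,0]$ and $|Rm|(y,0)=1$;*
- *$\boldsymbol\mu(B,g(t),\tau)\ge-\delta_2$ whenever $0<\tau\le-t\le F_0$.*

*Proof.* Otherwise there are such flows with $F_0\to\infty$. By Lemma 2.1 and Hamilton's compactness theorem [Ha], they subconverge to a complete non-flat ancient flow with bounded curvature. Transplanting test functions shows that the limit satisfies $\boldsymbol\mu(M,g(t),\tau)\ge-\delta_2$ for $0<\tau\le-t$.

It remains to treat $\tau>-t$. An ancient solution has $R\ge0$, so $\boldsymbol\mu(M,g(t),\tau)+\frac m2\log\tau$ is nondecreasing in $\tau$. For $t'<t$, monotonicity along the flow then gives
$$\boldsymbol\mu(M,g(t),\tau)\ge\boldsymbol\mu(M,g(t'),\tau+t-t')\ge-\delta_2-\frac m2\log\frac{\tau+t-t'}{-t'}.$$
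Letting $t'\to-\infty$ yields $\boldsymbol\nu(M,g(t))\ge-\delta_2$ for all $t\le0$. This contradicts (1.1). ∎

## 5. The pseudo-locality theorem

Assume the hypotheses of Theorem 1.2. Put $\delta_2=\frac12(\delta_1+\delta_*)<1$, take $F_0$ from Proposition 4.2, and set
$$K=8(64mF_0)^2,\qquad L=8+4m\sqrt K.$$
Choose $a_0\ge2$ with $C_0e^{-a_0^2/4}\le\delta_2-\delta_1$. From now on, constants depend only on $m$ and $\delta_1$.

**Proposition 5.1 (Improvement of a rough bound at the center).** *Suppose $T\ge1$ and*
$$t|Rm|\le K\quad\text{on }B_t(x_0,\sqrt t)\tag{5.1}$$
*for $0<t\le1$. Let $\ell\ge0$ satisfy $b:=A-2\ell-L\ge a_0$, and put $\epsilon^2=\delta+C_0e^{-b^2/4}\le\delta_2$. Then:*

*(i) $\boldsymbol\mu(B_s(x_0,\ell+1),g(s),\tau)\ge-\epsilon^2$ for $\frac14\le s\le1$ and $0<\tau\le T-s$.*

*(ii) If $T>1$, then $|Rm|\le\min\{K/2,C\epsilon\}$ on $\{\frac12\le t\le1,\ d_t\le\ell\}$.*

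*Proof.* *Step 1. The entropy bound.*

Rescale parabolically so that $s+\tau$ becomes $1$. Distances grow by a factor of at most $2$. Lemma 2.3 gives a barrier with $\Omega_0(1)\subset B_0(x_0,A)$, and the rescaled image of $\{t\le s,\ d_t\le\ell+1\}$ lies in $\{\rho<-b\}$. Now (i) follows from (3.2) and (1.3).

*Step 2. Choice of a point.*

On the compact set $\mathcal D=\{\frac14\le t\le1,\ d_t\le\ell+1\}$ define
$$\sigma=\min\Big\{\ell+1-d_t,\ \sqrt{t-\tfrac14}\Big\}.$$
Let $\sigma^2|Rm|$ attain its maximum at $(y,s)$. Write $\sigma_0=\sigma(y,s)$, $Q=|Rm|(y,s)$ and $F=\sigma_0\sqrt Q$. We may assume $F>0$. On the set in (ii) we have $\sigma\ge\frac12$, hence $|Rm|\le4F^2$. So it suffices to show
$$F<64mF_0\qquad\text{and}\qquad F^2\le C\epsilon.\tag{5.2}$$

On $\{s-\frac12\sigma_0^2\le t\le s,\ d_t\le d_s(y)+\frac12\sigma_0\}$ we have $\sigma\ge\frac12\sigma_0$, and so $|Rm|\le4Q$. Apply Lemma 2.2 with $r_0=\min\{Q^{-1/2},\sigma_0/4\}$ and $D=d_s(y)+\sigma_0/4$. It shows that this set contains
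$$\mathcal P=B_s(y,\sigma_0/8)\times\Big[s-\frac{r_0\sigma_0}{64m},\,s\Big].$$
In particular, (i) applies to the time slices of $\mathcal P$.

*Step 3. The rough estimate.*

If $F\ge64mF_0$, then $r_0=Q^{-1/2}$. After rescaling by $Q$, the cylinder $\mathcal P$ has radius and duration at least $F_0$. Together with (i), this contradicts Proposition 4.2. The first inequality of (5.2) follows.

*Step 4. The sharp estimate.*

By Step 3 there is $r=c\sigma_0$ such that $4Qr^2\le1$ and $B_s(y,r)\times[s-r^2,s]\subset\mathcal P$. By (i), this cylinder satisfies the hypotheses of Lemma 2.1 after rescaling.

Let $\tau_j\downarrow0$ with $s+\tau_j\le T$. Let $\phi_j^2$ be the Gaussian of variance $2\tau_j$ in normal coordinates at $y$, cut off on a small fixed ball and normalized. Then $\phi_j^2dv_s$ converges to the unit mass at $y$, and $\mathcal W(g(s),\phi_j,\tau_j)\to0$.

Apply Theorem 3.1 as in Step 1. The integrals there are scale invariant. We obtain positive conjugate heat solutions $u_j$ on the cylinder, of mass at most $2$, with $u_j(\cdot,s)\ge\phi_j^2$ and
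$$\iint(\tau_j+s-t)|S_j|^2u_j\le\epsilon^2+o(1).$$
By interior estimates, a subsequence converges smoothly in the open cylinder to a solution $u$. By the maximum principle, $u$ dominates the Dirichlet fundamental solution with pole $(y,s)$, and hence is positive. Fatou's lemma gives $\iint(s-t)|S|^2u\le\epsilon^2$.

Proposition 4.1, rescaled by $r$, now yields
$$Qr^2\le\tfrac18\cdot4Qr^2+C\epsilon.$$
Thus $F^2\le C\epsilon$, which completes (5.2). ∎

*Proof of Theorem 1.2.* We may assume $A\ge L+a_0+2$, since otherwise the statement is vacuous for large $C$.

*Step 1. The curvature estimate.*

By smoothness, (5.1) holds for small $t$. Let $T_1\le T$ be the largest time up to which it holds. If $T_1<T$, rescale so that $T_1=1$. Proposition 5.1(ii) with $\ell=1$ gives $|Rm|\le K/2$ on $\{d_1\le1\}$ at time $1$. Then (5.1) persists slightly beyond $T_1$, a contradiction.

So (5.1) holds on $(0,T]$, and Proposition 5.1 applies at every scale. Part (ii) extends to the case $T=1$ by continuity.

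Given $(x,t)$, rescale so that $t=1$ and take $\ell=d_1(x)$. Then $b=a-L$, and
$$|Rm|(x,1)\le C\sqrt\delta+Ce^{-(a-L)^2/8}.$$
Enlarging $C$ gives (1.4).

*Step 2. The injectivity radius estimate.*

Keep $t=1$, let $\Lambda=\min\{a,\sqrt{\log(1/\delta)}\}$, and now take $\ell=d_1(x)+a/4$. For $a\ge C$, Lemma 2.2 with $r=K^{-1/2}$ shows that $B_1(x,a/8)\times[\frac12,1]\subset\{d_t\le\ell\}$. Proposition 5.1 and Lemma 2.1 then give $i:=\mathrm{inj}(x,1)\ge c$. This proves (1.5) when $\Lambda$ is bounded.

So assume that $\Lambda$ is large and $i\le\Lambda/100$. Proposition 5.1 gives
$$|Rm|\le e^{-c\Lambda^2}\ \text{ on }B_1(x,\Lambda/8)\times[\tfrac12,1],\qquad\boldsymbol\mu\big(B_1(x,\Lambda/8),g(\tfrac12),\tfrac12\big)\ge-e^{-c\Lambda^2}.\tag{5.3}$$
Let $\pi$ be the exponential map of $g(1)$ at $x$, restricted to $\{|v|<\Lambda/8\}$. It is a local diffeomorphism. The metric $\tilde g=\pi^*g(\frac12)$ is Euclidean up to a factor $1+O(\Lambda^2e^{-c\Lambda^2})$.

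Let $\tilde\phi^2$ be $e^{-|v|^2/2}$, cut off between the radii $\Lambda/16$ and $\Lambda/8$ and normalized with respect to $\tilde g$. The Euclidean Gaussian has zero entropy, so $\mathcal W(\tilde g,\tilde\phi,\frac12)\le e^{-c'\Lambda^2}$.

Define $\phi^2(p)=\sum_{\pi(v)=p}\tilde\phi^2(v)$. Then $\int\phi^2dv_{1/2}=1$, and $|\nabla\phi|^2\le\sum|\nabla\tilde\phi|^2$ by Cauchy-Schwarz. Hence
$$\mathcal W(g(\tfrac12),\phi,\tfrac12)\le\mathcal W(\tilde g,\tilde\phi,\tfrac12)-\int\tilde\phi^2\log\frac{\phi^2\circ\pi}{\tilde\phi^2}\,dv_{\tilde g},\tag{5.4}$$
where the last integrand is nonnegative.

By Klingenberg's lemma there is $v_0$ with $|v_0|=2i$ and $\pi(v_0)=x$. For $|v|\le1$, lift the path $\lambda\mapsto\pi(\lambda v)$, $0\le\lambda\le1$, starting from $v_0$. Its endpoint $v'$ satisfies $\pi(v')=\pi(v)$ and $v'\ne v$. The Gauss lemma gives $|v'|\le2i+1$. So the last integral in (5.4) is at least $ce^{-(2i+1)^2/2}$.

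Comparing with (5.3), we get $ce^{-(2i+1)^2/2}\le e^{-c\Lambda^2}+e^{-c'\Lambda^2}$. Thus $i\ge C^{-1}\Lambda$. ∎

*Proof of Corollary 1.4.* The symmetrization estimate [WA, Lemma 3.5] gives, for every $\tau>0$,
$$\boldsymbol\mu(B_0(x_0,r),g(0),\tau)\ge m\log(1-\delta)-\tau/r^2.$$
For each $t$, apply Theorem 1.2 on $[0,t]$ with $A=r/\sqrt t$, $\delta_1=\delta_*/2$, and $2m\delta+t/r^2$ in place of $\delta$. On $B_t(x_0,r/4)$ we have $a\ge A/2$, so the exponential term in (1.4) is at most $C/A$. ∎

## 6. Optimality

**Proposition 6.1 (Local entropy of a large sphere).** *There are $c,C,A_0>0$, depending on $m$, such that the following holds. If $A\ge A_0$ and $0<\kappa\le cA^{-2}$, then a ball $B$ of radius $A$ in the sphere of curvature $\kappa$ satisfies*
$$\boldsymbol\mu(B,g,1)\ge cA^{-2}e^{-A^2/4}-C\kappa^2.$$

*Proof.* Let $r$ be the distance from the center. Put
$$\beta=\tfrac14-\tfrac13(m-1)\kappa,\qquad f=\beta r^2+f_0,\qquad u=(4\pi)^{-m/2}e^{-f},$$
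with $f_0$ chosen so that $d\gamma=u\,dv$ is a probability measure on $\{r<2A\}$. On this set,
$$\Delta r^2=2m-\tfrac23(m-1)\kappa r^2+O(\kappa^2r^4),\qquad dv=\big(1-\tfrac16(m-1)\kappa r^2+O(\kappa^2r^4)\big)dx.$$
The second expansion gives $f_0=\frac13m(m-1)\kappa+O(\kappa^2+e^{-A^2/2})$. By the first expansion and the choice of $\beta$,
$$w:=2\Delta f-|\nabla f|^2+R+f-m=f_0-\tfrac13m(m-1)\kappa+O(\kappa^2r^4).$$
Hence $w\ge-C\kappa^2(1+r^4)-Ce^{-A^2/2}$.

By symmetrization it suffices to consider radial test functions $\psi\sqrt u$, supported in $B$, with $\int\psi^2d\gamma=1$. Let $H=\int\psi^2\log\psi^2d\gamma$. By (2.1),
$$\mathcal W(g,\psi\sqrt u,1)=4\int|\psi'|^2d\gamma-H+\int w\psi^2d\gamma.$$
The radial part of $\gamma$ is $e^{-U}dr$ on $(0,2A)$, where
$$U''=2\beta+\frac{(m-1)\kappa}{\sin^2(\sqrt\kappa r)}\ge\frac12+\frac1{8A^2}.$$
The one-dimensional Bakry-Émery inequality [BE] therefore gives $4\int|\psi'|^2d\gamma\ge(1+\frac1{4A^2})H$.

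Next apply $xy\le x\log x-x+e^y$ with $x=\psi^2$ and $y=r^4/(64A^2)\le r^2/16$. This gives $\int r^4\psi^2d\gamma\le64A^2H+C$. When $\kappa A^2$ is small, we conclude that
$$\mathcal W(g,\psi\sqrt u,1)\ge\frac H{8A^2}-C\kappa^2-Ce^{-A^2/2}.$$
Finally, Jensen's inequality gives
$$H\ge-\log\gamma(B)\ge\gamma(\{A<r<A+A^{-1}\})\ge ce^{-A^2/4}.$$
Taking $A_0$ large finishes the proof. ∎

*Proof of Theorem 1.3.* (a) Start the flow from the sphere of curvature $\kappa=c'(\sqrt\delta+A^{-1}e^{-A^2/8})$, with $c'$ small. Rescaling the scale $t\le1$ to $1$ replaces $\kappa$ by $\kappa t$. So Proposition 6.1 gives (1.3). The flow exists on $[0,1]$, and its curvature increases.

(b) By (1.1), there is a non-flat ancient flow with $\boldsymbol\nu\ge-\delta$. After a time translation, $Rm(x_0,0)\ne0$ for some $x_0$. Its restriction to $[-T,0]$ satisfies the hypotheses for every $A$ and $T$, while $T|Rm|(x_0,0)\to\infty$.

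(c) The $\boldsymbol\nu$-entropy of a shrinking soliton is attained by its potential [LW, Theorem 1.1]. This gives $\boldsymbol\nu(\mathbb S^2)=\log2-1$ and $\boldsymbol\nu(\mathbb S^3)=\log(2\sqrt\pi)-\frac32$. It remains to show $\delta_*\ge-\boldsymbol\nu(\mathbb S^m)$ for $m\le3$.

Consider an ancient flow as in (1.1). It has nonnegative curvature by [Ch], and the test function of Lemma 2.1 shows that it is non-collapsed at all scales. By [Pe, Proposition 11.2], it has a smooth non-flat shrinking soliton as a blow-down limit. This limit also has $\boldsymbol\nu\ge-\delta$.

By the classification in these dimensions (see [CCZ]), the limit is a finite quotient of $\mathbb S^m$ or of $\mathbb S^2\times\mathbb R$. Passing to a finite quotient does not increase the soliton entropy, and $\boldsymbol\nu(\mathbb S^2\times\mathbb R)=\boldsymbol\nu(\mathbb S^2)<\boldsymbol\nu(\mathbb S^3)$. Hence $-\delta\le\boldsymbol\nu(\mathbb S^m)$. ∎

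Buzano and S. Wang [BW] use the same classification to treat the entropy of closed three-manifolds.

**Remark 6.2 (One scale is not enough).** For $m\ge3$, (1.3) cannot be assumed at $t=T$ alone. Let $x_0$ be the tip of the Bryant soliton, on which $R\ge c/(1+d_0)$ and $\boldsymbol\mu(M,g,1)>-\infty$. For fixed $A$,
$$\boldsymbol\mu(B_0(x_0,A\sqrt T),g,T)\ge\boldsymbol\mu(M,g,1)+\frac{c(T-1)}{1+A\sqrt T}-\frac m2\log T.$$
The right side is positive for large $T$, but $T|Rm|(x_0,T)\to\infty$.

## 7. Further questions

Theorems 1.2 and 1.3 identify the threshold for pseudo-locality with $\delta_*(m)$ in every dimension, but compute it only for $m\le3$.

**Question 7.1.** *Is $\delta_*(m)=-\boldsymbol\nu(\mathbb S^m)$ for all $m\ge4$?*

A positive answer would imply the inequality $\boldsymbol\nu(M,g)\le\boldsymbol\nu(\mathbb S^m)$ for closed manifolds, conjectured in [WB, Conjecture 9.3]. Indeed, a closed flow with finite $\boldsymbol\nu$ becomes singular in finite time, while Theorem 1.2 forbids this when $\boldsymbol\nu>-\delta_*$.

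The entropy hypothesis excludes collapsed initial metrics, so our method also leaves the following open.

**Question 7.2.** *Does every smooth complete Ricci flow that starts from a metric of bounded curvature have bounded curvature for a short time, without a lower bound on the initial injectivity radius?*
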